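\documentclass[10pt,a4paper]{article}
\usepackage{fullpage,mathtools,amssymb,amsthm,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{mydef}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\g}{\mathbf{g}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\tr}{\mathrm{tr}}
\renewcommand{\Re}{\mathrm{Re}}
\newcommand{\dr}{\partial}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Sy}{\mathcal{S}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\ab}{\underline{\alpha}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\sfb}{\mathsf{b}}
\newcommand{\sv}{\mathsf{V}}
\newcommand{\pol}{\mathfrak{e}}

\title{Gravitational geons in vacuum and\\ Burnett's conjecture beyond conjugate points}
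\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct solutions of the Einstein vacuum equations in $3+1$ dimensions in which gravitational radiation is held together by its own gravity for all future time. They are future geodesically complete, their slices are compact nilmanifolds, and the radiation stays in a closed tube of arbitrarily small relative width. The mechanism is that, at the scale of diffraction, the amplitudes of two counter-propagating waves obey a nonlinear Schr\"odinger--Newton system. We show that solutions of this system are realised by exact vacuum spacetimes, for all future time if they are stationary. Rescalings of these spacetimes converge in Burnett's sense to a solution of the Einstein--null dusts system in which every dust ray has infinitely many conjugate points. No continuous symmetry is imposed on the vacuum metrics.
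\end{abstract}

\tableofcontents

\section{Introduction}

This article is about high-frequency solutions of the Einstein vacuum equations
\begin{equation}\label{EVE}
\Ric(\g)=0
\end{equation}
in $3+1$ dimensions. In the existing constructions, the waves curve the large-scale geometry but their amplitudes obey linear equations, and they are followed only while their wave fronts stay regular. We study a regime in which neither restriction holds, and we follow it for an infinite time. Sections \ref{sec burnett} and \ref{sec geon} describe the result from two points of view. The precise statements are in Section \ref{sec statement}.

\subsection{Burnett's conjecture and conjugate points}\label{sec burnett}

Burnett \cite{Bur} considered vacuum metrics $\g_\lambda$ with uniformly bounded first derivatives such that
\begin{equation}\label{CV}
\g_\lambda\to\g_0\ \text{ locally uniformly},\qquad \dr\g_\lambda\rightharpoonup\dr\g_0\ \text{ weakly in }L^2_{loc}.
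\end{equation}
He conjectured that the possible limits $\g_0$ are exactly the solutions of the massless Einstein--Vlasov system. Huneau and Luk \cite{HLwave} proved that limits solve this system, in generalised wave coordinates and under a bound on the frequency. The converse is known for small solutions with $\mathbb U(1)$ symmetry \cite{HL18,HL25}, for two null dusts in double null gauge \cite{LR}, and, by the work of Touati \cite{Tou23,Tou24}, for small solutions with any finite number of null dusts. We refer to the survey \cite{HLsurvey}.

All these constructions rest on regular optical functions. A ray of a regular optical function has no pair of conjugate points, so the method stops when the matter focuses. Going further is raised as an open problem in \cite{Tou24}. The examples that we know to be global in time have two Killing fields, see \cite{Lott} and \cite{HLsurvey}.

\begin{thm}[Rough version, from the point of view of Burnett's conjecture]
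There is a solution of the Einstein--null dusts system, with infinitely many conjugate points on every dust ray, which is a limit in the sense of \eqref{CV} of future complete vacuum metrics with uniformly bounded first derivatives. The convergence is uniform up to future infinity.
\end{thm}

We avoid caustics by giving up optical functions. The dusts are \emph{twisting}: their covectors are contact forms. The torus of phases of geometric optics is then replaced by a compact quotient of the Heisenberg group.

\subsection{Geons}\label{sec geon}

Wheeler \cite{Whe} proposed that radiation could form an object bound by its own gravity, which he called a geon. Ernst \cite{Ern} studied straight and toroidal electromagnetic geons, made of two beams running in opposite directions. Such beams attract each other, while parallel beams do not \cite{TEP}. Brill and Hartle \cite{BH} proposed a geon made of gravitational waves alone, see also \cite{AB}. These works solve averaged equations. The same is true of the rigorous static solutions of \cite{AFT}, in which the radiation is a Vlasov field. We know of no earlier proof that \eqref{EVE} itself has solutions of this kind.

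\begin{thm}[Rough version, from the point of view of geons]
There are future complete vacuum spacetimes with compact slices in which two counter-propagating gravitational waves bind each other forever inside a closed tube. The ratio of the width of the tube to the diameter of space can be arbitrarily small.
\end{thm}

The slices carry Nil geometry. Future complete vacuum spacetimes with compact slices were known without symmetry near the Milne model \cite{AM}. For other topologies, the results we know assume a Killing field, see for instance \cite{CBM,Rin}.

\subsection{A discussion of transparency}

In \cite{CB69,Tou23,Tou24} the leading amplitude solves a linear transport equation. This property is called transparency. It fails when a wave of wavelength $\lambda$ also varies transversally on the scale $\sqrt\lambda$. Its energy density then has fluctuations of size $1$ on that scale. These create a Newtonian potential of size $\lambda$, which is invisible in the limit \eqref{CV} but shifts the phase of the opposite wave by an amount of size $1$.

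This is the scaling of diffractive optics with rectification \cite{JMR}. For a single gravitational wave, diffractive expansions were studied formally in \cite{AH}. The main difficulty in justifying our expansion is that the potential solves a wave equation, so that a direct estimate of its coupling to the waves loses a power of $\lambda$ in the exponent of Gr\"onwall's lemma. We remove this loss by a normal form in the spirit of the subsonic limit of Zakharov-type systems \cite{MN}, and by a gauge which fixes the mean speed of light along the beams.

\subsection{Notations and tools}

\paragraph{The nilmanifold.} On $\R^3$ set
\[
e_1=\dr_x,\qquad e_2=\dr_y+\sqrt2\,x\,\dr_z,\qquad e_3=\dr_z,\qquad \theta=dz-\sqrt2\,x\,dy,
\]
so that $[e_1,e_2]=\sqrt2e_3$. Fix an integer $q\ge1$ and define $\ell>0$ by $\sqrt2\ell^2=2\pi q$. Let $\N$ be the quotient of $\R^3$ by the maps sending $(x,y,z)$ to $(x+\ell,y,z+\sqrt2\ell y)$, $(x,y+\ell,z)$ and $(x,y,z+2\pi)$. It is a circle bundle of degree $q$ over $\mathbb T^2=\R^2/\ell\mathbb Z^2$. The involutions
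\[
\iota_1(x,y,z)=(-x,-y,z),\qquad \iota_2(x,y,z)=(x,-y,-z)
\]
act on $\N$. A tensor is called \emph{invariant} if both preserve it. All our metrics are invariant.

Greek indices run over $0,1,2,3$, the indices $i,j$ over $1,2,3$, and $a,b$ over $1,2$. We write $\Delta=e_1^2+e_2^2$, which is the flat Laplacian on functions on $\mathbb T^2$. The mean over $\N$ is $\av f$ and the mean over the fibres is $\av f_z$. The \emph{slow} and \emph{fast} parts of $f$ are $f^S=\av f_z-\av f$ and $f^F=f-\av f_z$. The $H^k(\N)$ norm, defined with $e_1,e_2,e_3$, is $\|\cdot\|_k$.

\paragraph{Homogeneous metrics.} For positive functions $A,B_1,B_2$ of $t$, let
\begin{equation}\label{gbar}
\bar\g=A^2(-dt^2+\theta^2)+B_1^2dx^2+B_2^2dy^2,\qquad b_a=\frac A{B_a},\quad \kappa=\frac{A'}A,\quad \kappa_a=\frac{B_a'}{B_a}.
\end{equation}
In the frame $E_0=\dr_t$, $E_a=b_ae_a$, $E_3=e_3$ we have $\bar\g=A^2\eta$, where $\eta$ is the Minkowski matrix. The mean of the components of an invariant symmetric $2$-tensor is diagonal. The Ricci tensor of $\bar\g$ is diagonal, with
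\begin{equation}\label{ricbar}
\begin{gathered}
\Ric_{aa}=\kappa_a'+(\kappa_1+\kappa_2)\kappa_a-b_1^2b_2^2,\qquad \Ric_{33}=\kappa'+(\kappa_1+\kappa_2)\kappa+b_1^2b_2^2,\\
\Ric_{00}+\Ric_{11}+\Ric_{22}+\Ric_{33}=2\kappa_1\kappa_2+2\kappa(\kappa_1+\kappa_2)-b_1^2b_2^2 .
\end{gathered}
\end{equation}
Set $\alpha=dt-\theta$, $\ab=dt+\theta$ and $L=E_0+E_3$. Let $\T$ be the plane of trace-free symmetric tensors with only $ab$ components. The orthonormal frame $E_\mu/A$ is parallel along $\dr_t$. Along $E_3$, the pair $(E_1/A,E_2/A)$ rotates at the rate $b_1b_2/\sqrt2$. So the connection matrix of $\nabla_L$ acts on $\T$ as $\sqrt2b_1b_2J$, where $J$ is a constant rotation with $J^2=-1$. We fix $\pol\in\T\otimes\mathbb C$ with $J\pol=i\pol$, normalised so that $c\mapsto\Re(c\pol)$ is an isometry from $\mathbb C$ to $\T$.

\paragraph{Plane waves.} For a covector $\xi\ne0$ and a symmetric tensor $h$, let
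\[
\xi\odot Y=\xi\otimes Y+Y\otimes\xi,\qquad P_\xi h=h(\xi^\sharp,\cdot)-\tfrac12(\tr_\eta h)\,\xi .
\]
The symbol of twice the linearised Ricci tensor is $h\mapsto\eta(\xi,\xi)h-\xi\odot P_\xi h$. The map $P_\xi$ is onto, and
\begin{equation}\label{Pxi}
P_\xi(\xi\odot Y)=\eta(\xi,\xi)Y .
\end{equation}
If $\xi$ is a multiple of $\alpha$ or $\ab$, then $\ker P_\xi=\T\oplus(\xi\odot\R^4)$. We let $\mathcal C_\xi$ be the orthogonal complement of this kernel for the Euclidean product of components. All tensor spaces are complexified when needed.

\paragraph{Symbols.} $\Sy$ is the algebra of functions of $(t,\vartheta,p)\in[1,\infty)\times\mathbb S^1\times\N$ that are bounded together with all their derivatives in $t\dr_t$, $\dr_\vartheta$, $e_i$. They are regarded as functions on spacetime by setting $\vartheta=t$. When $t$ is restricted to an interval depending on a parameter $T$, the bounds are uniform in $T$.

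\subsection{The background null dusts spacetime}

Our background is
\begin{equation}\label{g0}
\g_0=t(-dt^2+\theta^2)+t^2(dx^2+dy^2),\qquad t>0 .
\end{equation}
Its frame, in which $E_a=t^{-1/2}e_a$, is the \emph{reference frame}. By \eqref{ricbar},
\[
\Ric(\g_0)=\frac3{4t^2}\left(\alpha\otimes\alpha+\ab\otimes\ab\right).
\]
The covectors $\alpha,\ab$ are null and geodesic, and $t^{-2}\alpha$, $t^{-2}\ab$ are divergence free. So $\g_0$ solves the Einstein--null dusts system, and hence the massless Einstein--Vlasov system with a measure-valued density. It is a self-similar Bianchi II metric, and we refer to \cite{Bar} for Bianchi II spacetimes with massless Vlasov matter. Indeed, on the universal cover,
\[
\delta_\lambda^*\g_0=\lambda^{-3}\g_0,\qquad \delta_\lambda(t,x,y,z)=(t/\lambda,\ x/\sqrt\lambda,\ y/\sqrt\lambda,\ z/\lambda).
\]

Along a dust ray, $s=t^2/2$ is an affine parameter. The metric is symmetric under rotations about the fibre, so the transverse Jacobi equation is scalar. It reads $\ddot j=-\frac3{8s^2}j$, and its solutions are spanned by $t^{1\pm i/\sqrt2}$. Therefore \emph{the points of a dust ray at times $t$ and $e^{\sqrt2\pi}t$ are conjugate, for every $t$}.

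\subsection{Statement of the result}\label{sec statement}

\begin{mydef}\label{def profile}
A \emph{profile} is a smooth function $\psi(\tau,p)\in\mathbb C$, with $\tau$ in an interval and $p\in\N$, such that $\psi\circ\iota_1=\psi$, such that $\psi$ has finitely many Fourier modes in $z$ and $\av\psi_z=0$, and which solves the Schr\"odinger--Newton system
\begin{equation}\label{SN}
\left\{\begin{aligned}
&2e_3(\dr_\tau+i\sqrt2)\psi+\Delta\psi-4\varphi\,e_3^2\psi=0,\\
&-\Delta\varphi=\tfrac12(\varrho\circ\iota_2-3),\qquad \varrho=\av{|e_3\psi|^2}_z,\qquad \av\varrho=3 .
\end{aligned}\right.
\end{equation}
Here $\varphi(\tau)$ is a function on $\mathbb T^2$ whose mean is a constant $c_0$. The profile is \emph{stationary} if it does not depend on $\tau$.
\end{mydef}

To a profile we attach the tensor $h_\psi=t^{-1}(F^++F^-+\Phi)$, where
\[
F^+=\Re\big(\psi(\tau,x,y,z-t)\,\pol\big),\qquad F^-=\iota_2^*F^+,\qquad \Phi=(\varphi\circ\iota_2)\,\alpha\otimes\alpha+\varphi\,\ab\otimes\ab .
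\]

\begin{thm}\label{main}
Let $\psi$ be a profile.
\begin{itemize}
\item[(A)] If $\psi$ is stationary, there are $t_0>0$ and a smooth solution $\g$ of \eqref{EVE} on $[t_0,\infty)\times\N$ which is future causally geodesically complete and has the form \eqref{ansatz}.
\item[(B)] If $\psi$ is defined for $\tau\in[0,\tau_1]$, then for every large $T$ there is a smooth solution $\g$ of \eqref{EVE} on $[T,e^{\tau_1}T]\times\N$ of the form \eqref{ansatz}, with $\tau=\log(t/T)$.
\end{itemize}
In the reference frame,
\begin{equation}\label{ansatz}
\g=t\big(\eta+\bar h(t)+h_\psi+r\big),\qquad |E^I\bar h|\le Ct^{-\frac14-|I|},\quad |E^Ir|\le Ct^{-\frac54}\quad\text{for }|I|\le2,
\end{equation}
where $C$ depends only on $\psi$ and $q$.
\end{thm}

\begin{thm}\label{geon}
There is $C=C(q)$ with the following property. For every $n\ge1$ there are a stationary profile $\psi=\chi_n/n$, with $e_3\chi_n=in\chi_n$ and $\av{|\chi_n|^2}=3$, and a point $x_n\in\mathbb T^2$ such that
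\begin{equation}\label{conc}
\big\langle|\chi_n|^2\,\mathbf 1_{\{d(\cdot,x_n)\ge R/n\}}\big\rangle\le \frac C{\log R}\qquad\text{for all }R\ge2 .
\end{equation}
In the corresponding spacetime of Theorem \ref{main}(A), the electric and magnetic parts of the Weyl tensor relative to the slices satisfy
\begin{equation}\label{BR}
t^4\big(|\mathbf E|^2+|\mathbf B|^2\big)\longrightarrow n^2|\chi_n|^2\qquad\text{uniformly on $\N$ as }t\to\infty .
\end{equation}
\end{thm}

\begin{cor}\label{cor}
Let $\g$ be given by Theorem \ref{main}(A) and lifted to the universal cover. For small $\lambda$, the future complete vacuum metrics $\g_\lambda=\lambda^3\delta_\lambda^*\g$ satisfy, on all of $[1,\infty)\times\R^3$,
\[
|t^{-1}(\g_\lambda-\g_0)|\lesssim\lambda^{1/4},\qquad |E^I(t^{-1}\g_\lambda)|\lesssim\lambda^{1-|I|}\quad\text{for }|I|=1,2 .
\]
Moreover, $\g_0$ is also the limit in the sense of \eqref{CV} of future complete vacuum metrics $\g_{(n)}$ whose energy concentrates: there are sets $\Omega_n$, with measure tending to $0$ in every compact set, such that $\mathbf 1_{\Omega_n^c}\,\dr(\g_{(n)}-\g_0)\to0$ in $L^2_{loc}$.
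\end{cor}

We add a few remarks.
\begin{itemize}
\item \textbf{The binding.} By \eqref{conc} and \eqref{BR}, the Bel--Robinson energy stays for all time in a tube of relative width $O(1/n)$ around one fibre. This is an effect of the potential $\varphi$. If $\varphi$ is removed from \eqref{SN}, a packet of that width spreads in a time $\tau\sim1/n$, and the twist of the background only confines at the larger scale $n^{-1/2}$.
\item \textbf{Backreaction as a dynamical effect.} The first family in Corollary \ref{cor} consists of rescalings of one vacuum spacetime. The limit $\lambda\to0$ is its late-time limit, as in Lott's examples with $\mathbb T^2$ symmetry \cite{Lott}.
\item \textbf{What is not proved.} We cross conjugate points for the background \eqref{g0}, not for a general solution of the Einstein--Vlasov system. Our geons live in a closed expanding universe, and we do not obtain the asymptotically flat geon of \cite{BH}. We do not prove that they are stable.
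\item \textbf{The method.} We solve \eqref{EVE} to all orders in $t^{-1/2}$, using the Bianchi identities to dispose of the redundant equations, and then correct this solution. A similar division of the work appears in gluing problems such as \cite{Hin}. In case (A) the correction is solved backwards from $t=\infty$.
\end{itemize}

\section{The high-frequency ansatz}

In this section the given profile is denoted by $\psi_0$.

\subsection{Expansion of the metric}

We use formal series $\sum_jt^{-j/2}a_j(\tau,\vartheta,p)$. Each $a_j$ is smooth and has finitely many Fourier modes in $(\vartheta,z)$. In case (A), $\tau=\log t$ and each $a_j$ is a polynomial in $\tau$. In case (B), $\tau=\log(t/T)\in[0,\tau_1]$. The \emph{order} of a series is the least $j/2$ with $a_j\neq0$. The vector field $E_0$ acts as $\dr_\vartheta+\dr_t$, and $\dr_t$ raises the order by $1$.

The mode on which $\dr_\vartheta=-im$ and $e_3=in$ has covector $\xi=-m\,dt+n\theta$. It is called \emph{null} if $m=\pm n\ne0$ and \emph{elliptic} if $m^2\ne n^2$. The remaining mode $m=n=0$ splits into its \emph{mean} over $\N$ and a \emph{slow} part.

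We look for an invariant formal metric
\begin{equation}\label{formal}
\g=A^2(\eta+h),\qquad A=t^{1/2}e^{\sa},\quad B_a=te^{\sfb_a},\qquad h=t^{-1}(F^++F^-+\Phi)+R_0+R_1,
\end{equation}
written in the frame of the metric $\bar\g$ in \eqref{gbar}. The unknowns are as follows.
\begin{itemize}
\item $\sa$ and $\sfb_a$ depend only on $t$.
\item $F^+=\Re(\psi(x,y,z-\vartheta)\pol)$ with $\av\psi_z=0$, and $F^-=\iota_2^*F^+$.
\item $\Phi$ is the sum of a slow tensor and the fixed tensor $c_0(\alpha\otimes\alpha+\ab\otimes\ab)$.
\item $R_0$ has only null modes, with values in $\mathcal C_\xi$, and $R_1$ has only elliptic modes.
\end{itemize}
We call $\U=(\sa,\sfb_1,\sfb_2,\psi,\Phi)$ the principal unknown. We require $\U-\U_0$ to have positive order, where $\U_0$ is given by $\sa=\sfb_a=0$ and the profile $\psi_0$. Then $E_a$ raises the order by $\frac12$, and the connection coefficients of $\bar\g$ have order $1$.

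A quantity $X(\U)$ is said to be $O(\sigma)$ if it has order at least $\sigma$ and if, for all $\U,\U'$,
\[
\mathrm{ord}\big(X(\U)-X(\U')\big)\ge\sigma+\mathrm{ord}(\U-\U').
\]
Its coefficient of $t^{-\sigma}$ then depends only on $\U_0$. In case (A), this coefficient will always be independent of $\tau$.

We impose the following part of the Einstein equations.
\begin{itemize}
\item[(E1)] On null modes, the component of $\Ric$ in $\xi\odot\R^4$ vanishes.
\item[(E2)] On elliptic modes, $2\Ric+\xi\odot P_\xi R_1=0$.
\item[(E3)] On null modes, the component of $\Ric$ in $\T$ vanishes.
\item[(E4)] The slow part of $2\Ric$ equals $E^\perp\odot Y$. Here $E^\perp=(0,E_1,E_2,0)$, and $Y_\nu=E_ah_{a\nu}-\frac12E^\perp_\nu\tr_\eta h$ is computed on the slow part of $h$.
\item[(E5)] The means of $\Ric_{11}$, $\Ric_{22}$ and $\Ric_{00}+\Ric_{33}$ vanish.
\end{itemize}
These conditions are compatible with invariance.

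\subsection{Expansion of the Ricci tensor}

\begin{lemma}\label{slave}
For every $\U$, the equations (E1) and (E2) have a solution $R_0=O(\frac32)$, $R_1=O(2)$.
\end{lemma}

\begin{proof}
On null and elliptic modes, the part of $2\Ric$ that is linear in $h$ is $\eta(\xi,\xi)h-\xi\odot P_\xi h$, plus an operator that raises the order by $\frac12$. Each further factor of $h$ raises the order by $1$. The displayed symbol annihilates $F^\pm$. So the equations read
\[
\xi\odot P_\xi R_0=M_0(\U,R_0,R_1),\qquad \eta(\xi,\xi)R_1=M_1(\U,R_0,R_1).
\]
The left sides are invertible, and $M_0,M_1$ raise the order of differences in $(R_0,R_1)$ by at least $\frac12$. We have $M_0(\U,0,0)=O(\frac32)$. Moreover $M_1$ involves $\U$ and $R_0$ only through products with at least two factors of $h$, or through the coefficients of linear terms in $R_1$. Iteration converges order by order and gives the claim.
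\end{proof}

From now on $R_0,R_1$ are given by this lemma. Let $\nabla$ be the connection of $\bar\g$, acting on orthonormal components, and set $g=\eta+h$. Define $V^\mu=\g^{\rho\sigma}(\Gamma(\g)-\Gamma(\bar\g))^\mu_{\rho\sigma}$ and $\sv=A^2V$. We use the standard decomposition
\begin{equation}\label{deturck}
2\Ric(\g)=2\Ric(\bar\g)-g^{\rho\sigma}\nabla_\rho\nabla_\sigma h+Q(g)(\nabla h,\nabla h)+\mathrm{Riem}(\bar\g)*h+\LL_V\g .
\end{equation}
The quadratic form $Q$ is the usual one of wave coordinates, see \cite{CB09} or \cite[Section 2.2]{Tou24}. We need only one property of it: if $\xi$ is null and $k(\xi^\sharp,\cdot)=0$, then
\begin{equation}\label{Q}
Q(\eta)(\xi\otimes k,\xi\otimes k)=-\tfrac12|k|^2\,\xi\otimes\xi .
\end{equation}

\begin{prop}\label{expansion}
Let $\varrho^+=\av{|e_3\psi|^2}_z$, $\varrho^-=\varrho^+\circ\iota_2$ and $\mathsf m=\av{\varrho^\pm}$. The equations (E3), (E4) and (E5) take the form
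\begin{gather}
2e_3\Big(t\dr_t-1+\frac{t(\kappa_1+\kappa_2)}2+i\sqrt2\,tb_1b_2\Big)\psi+\sum_atb_a^2e_a^2\psi-\Phi(L,L)e_3^2\psi=O(\tfrac12),\label{P1}\\
\sum_atb_a^2e_a^2\Phi+\tfrac12(\varrho^+-\mathsf m)\,\alpha\otimes\alpha+\tfrac12(\varrho^--\mathsf m)\,\ab\otimes\ab=O(\tfrac12),\label{P2}\\
t^2\Ric(\bar\g)_{aa}=O(\tfrac12),\qquad t^2\big(\Ric(\bar\g)_{00}+\Ric(\bar\g)_{33}\big)-\mathsf m=O(\tfrac12).\label{P3}
\end{gather}
The left sides vanish at $\U=\U_0$.
\end{prop}

\begin{proof}
\emph{The wave part.} On the components of $h$, the operator $\eta^{\rho\sigma}\nabla_\rho\nabla_\sigma$ equals
\[
-E_0^2-(\kappa_1+\kappa_2)E_0+E_3^2+E_1^2+E_2^2
\]
plus connection terms. Applied to $F^+/t$, it gives
\[
\Big[2e_3\Big(\dr_t+\frac{\kappa_1+\kappa_2}2+\sqrt2b_1b_2J\Big)+E_1^2+E_2^2\Big]\frac{F^+}t+O(\tfrac52).
\]
Applied to $\Phi/t$, it gives $(E_1^2+E_2^2)\Phi/t+O(\frac52)$. On $R_0$ it gives $O(\frac52)$, and on $R_1$ it gives elliptic modes of size $O(2)$. The quasilinear part of $-g^{\rho\sigma}\nabla_\rho\nabla_\sigma h$ is
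\[
h(L,L)e_3^2F^+/t+h(E_0-E_3,E_0-E_3)e_3^2F^-/t+O(\tfrac52).
\]
At order $2$, only $\Phi/t$ contributes to the factor $h$ here, because $F^\pm$ has only $ab$ components.

\emph{The quadratic part.} Up to $O(\frac52)$, only the derivatives $E_0,E_3$ of $F^\pm/t$ contribute. Products of $F^+$ and $F^-$ have only elliptic modes. By \eqref{Q}, the other products give
\[
-\tfrac12t^{-2}\big(|e_3F^+|^2\alpha\otimes\alpha+|e_3F^-|^2\ab\otimes\ab\big),
\]
which has no component in $\T$. The term $\mathrm{Riem}(\bar\g)*h$ is $O(3)$. So all the terms of \eqref{deturck} other than $\LL_V\g$ are $O(2)$.

\emph{The gauge part.} We have $\sv_\nu=E^\rho h_{\rho\nu}-\frac12E_\nu\tr_\eta h+O(2)$. Since $P_\xi F^\pm=0$, this is $O(\frac32)$, and therefore
\[
(\LL_V\g)_{\mu\nu}=E_\mu\sv_\nu+E_\nu\sv_\mu+O(\tfrac52).
\]
On null modes this is $i\xi\odot\sv+O(2)$, so (E1) forces $\sv=O(2)$ on these modes. The elliptic modes and the mean of $\sv$ are $O(2)$, and its slow part is $Y+O(2)$. It follows that, up to $O(\frac52)$, the term $\LL_V\g$ has no $\T$ component on null modes, has no mean, and has slow part $E^\perp\odot Y$.

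Collecting these terms and multiplying by $t^2$ gives \eqref{P1}--\eqref{P3}. The equation for $F^-$ follows from the one for $F^+$ by invariance. At $\U_0$ we have $t\kappa_a=tb_a^2=1$, $\Phi(L,L)=4\varphi$ and $\mathsf m=3$. So the left sides vanish by \eqref{SN} and \eqref{ricbar}.
\end{proof}

\subsection{The hierarchy}

\begin{lemma}\label{hierarchy}
The system \eqref{P1}--\eqref{P3} has a formal solution $\U$.
\end{lemma}

\begin{proof}
Let $\mathcal P$ denote the left sides. Suppose that some $\U$ solves the system up to an error of order $\rho\ge\frac12$, with leading term $t^{-\rho}S$. If $D\mathcal P(\U_0)\delta\U=-t^{-\rho}S$ with $\delta\U=t^{-\rho}v(\tau,\cdot)$, then $\U+\delta\U$ has an error of order at least $\rho+\frac12$. So it is enough to solve this linear problem.

We use the following fact in case (A). If $\mathbf L$ has compact resolvent and $S$ is a polynomial in $\tau$, then $(\dr_\tau-\rho-\mathbf L)v=S$ has a polynomial solution. Indeed, on the finite-dimensional generalised eigenspace for $-\rho$, the operator $\rho+\mathbf L$ is nilpotent and we integrate. On the spectral complement we take $v=-\sum_j(\rho+\mathbf L)^{-j-1}\dr_\tau^jS$. In case (B), all the linear equations below are instead solved with zero data at $\tau=0$.

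Take the real $L^2$ product of the left side of \eqref{P1} with $e_3\psi$. The result is $t\dr_t\mathsf m+\mathsf m\,t\dr_t(\sfb_1+\sfb_2)$. So the linearised equation \eqref{P1} implies
\begin{equation}\label{mass}
t\dr_t(\delta\mathsf m+3\delta\sfb_1+3\delta\sfb_2)=\text{a known term}.
\end{equation}
We first treat $\delta\mathsf m$ as an independent unknown. By \eqref{ricbar} and $\kappa_1+\kappa_2\ne0$, the linearisation of \eqref{P3} together with \eqref{mass} is a first-order system with constant coefficients in $\tau$ for $(\delta\sa,\delta\sfb_a,t\dr_t\delta\sfb_a,\delta\mathsf m)$. We solve it.

Next, \eqref{P2} determines $\delta\Phi$ in terms of $\delta\psi$ and known terms, by inverting $\Delta$ on $\mathbb T^2$. Then \eqref{P1} becomes
\[
t\dr_t\delta\psi=\mathbf L\,\delta\psi+\text{known terms},\qquad \mathbf L=-\tfrac12e_3^{-1}\Delta+\mathbf K .
\]
Restrict to a finite set of nonzero $z$-modes containing those of $\psi_0$ and of the known terms. This set of modes is preserved by $\mathbf L$. On it, $e_3^{-1}\Delta$ is skew-adjoint and elliptic, and $\mathbf K$ is a real-linear operator that is bounded on every $H^s$. In case (A), $\mathbf L$ is independent of $\tau$ and has compact resolvent, and the solution given above is smooth by elliptic regularity. In case (B) the Cauchy problem is well posed in every $H^s$.

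Finally, the variation of $\mathsf m$ computed from $\delta\psi$ also satisfies \eqref{mass}. It therefore equals the $\delta\mathsf m$ used above. In case (A) this is because $t\dr_t$ is injective on $t^{-\rho}\R[\tau]$, and in case (B) because both vanish at $\tau=0$.
\end{proof}

\begin{lemma}\label{bianchi}
The resulting formal metric satisfies $\Ric(\g)=0$.
\end{lemma}

\begin{proof}
Suppose that $\Ric(\g)$ has finite order $\sigma$, with leading term $\mathcal R$. We expand the contracted Bianchi identities.

At order $\sigma$ they give $P_\xi\mathcal R=0$ on null and elliptic modes. On null modes, $\mathcal R\in\mathcal C_\xi$ by (E1) and (E3). On elliptic modes, $\mathcal R\in\xi\odot\R^4$ by (E2), and we use \eqref{Pxi}. In both cases $\mathcal R=0$.

Connection terms and products with $h$ have order at least $\sigma+1$. So at order $\sigma+\frac12$ the slow part of the identities gives $P_\zeta\mathcal R_\zeta=0$ for every nonzero frequency $\zeta$ of $\mathbb T^2$. By (E4), $\mathcal R_\zeta\in\zeta\odot\R^4$, so $\mathcal R_\zeta=0$ by \eqref{Pxi}.

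Thus $\mathcal R$ depends only on $t$. By invariance and (E5), $\mathcal R=\mathrm{diag}(-r,0,0,r)$, and its trace reversal is $\mathrm{diag}(0,-r,-r,0)$. All other modes of $\Ric(\g)$ have order at least $\sigma+\frac12$. The mean of the identities at order $\sigma+1$ therefore gives $2r/t=0$. This is a contradiction.
\end{proof}

We now sum the series by Borel's lemma and return to the reference frame, which is used in the rest of the article. For any metric, $V(\g)$ now denotes the gauge vector relative to $\g_0$.

\begin{prop}\label{app}
There is an invariant metric $\hat\g=t(\eta+\hat h)$, defined for large $t$ in case (A) and for $t\in[T,e^{\tau_1}T]$ with $T$ large in case (B), with the following properties.
\begin{itemize}
\item[(i)] $\Ric(\hat\g)\in t^{-N}\Sy$ for every $N$.
\item[(ii)] $\hat h=\bar h(t)+t^{-1}\hat h_1$, where $\bar h\in t^{-1/4}\Sy$ is diagonal, $\bar h_{00}+\bar h_{33}=0$, and $t^{-1}\hat h_1-h_{\psi_0}\in t^{-5/4}\Sy$.
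\item[(iii)] $(E_0^2-E_3^2)\hat h_1\in t^{-1}\Sy$.
\item[(iv)] The components $\hat\sv$ of $tV(\hat\g)$ satisfy $t\hat\sv\in\Sy$ and $t^2E_\mu\hat\sv\in\Sy$.
\end{itemize}
\end{prop}

\begin{proof}
Point (i) is Lemma \ref{bianchi}. For (ii), define $\bar h$ by $\bar\g=t(\eta+\bar h)$; the exponent $\frac14$ absorbs the powers of $\log t$. Point (iii) holds because the elliptic modes of $h$ are $O(2)$. For (iv), the proof of Proposition \ref{expansion} shows that the gauge vector relative to $\bar\g$ is $O(2)$, except for its slow part, which is $O(\frac32)$ and gains $\frac12$ under any $E_\mu$. Changing the reference metric from $\bar\g$ to $\g_0$ adds to $\hat\sv$ a function of $t$ in $t^{-1}\Sy$ and a term in $t^{-2}\Sy$.
\end{proof}

\subsection{Reformulation of Theorem \ref{main}}

We look for $\g=tg$ with $g=\eta+\hat h+w$. The structure coefficients of the reference frame are constants divided by $t$. So \eqref{deturck} takes the form
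\[
2\Ric(\g)=-g^{\rho\sigma}E_\rho E_\sigma g+\mathcal Q(g;Eg,t^{-1})+\LL_{V(\g)}\g,
\]
where $\mathcal Q$ is quadratic in $(Eg,t^{-1})$ with coefficients smooth in $g$. We introduce an unknown function $H(t)$ and solve the reduced equation
\begin{equation}\label{reduced}
2\Ric(\g)=\LL_{\Upsilon}\g,\qquad \Upsilon=V(\g)-V(\hat\g)-t^{-2}H\dr_t .
\end{equation}
Let $G^{\rho\sigma}=-g^{\rho\sigma}/g^{00}$ and
\[
P=-\dr_t^2+2G^{0j}E_j\dr_t+G^{ij}E_iE_j .
\]
Subtracting the expression of $2\Ric(\hat\g)$ turns \eqref{reduced} into
\begin{equation}\label{weq}
t^2Pw=tH'M+S,\qquad M_{\mu\nu}=-\frac{g_{0\mu}\delta^0_\nu+g_{0\nu}\delta^0_\mu}{g^{00}} .
\end{equation}
Up to the term coming from $[E_0,E_a]=-E_a/2t$, the quantity $-g^{00}t^{-2}S$ is
\begin{equation}\label{Sdef}
-(g^{\rho\sigma}-\hat g^{\rho\sigma})E_\rho E_\sigma\hat h+\big(\mathcal Q(g)-\mathcal Q(\hat g)\big)+\LL_{V(\hat\g)}(tw)+H\LL_{t^{-2}\dr_t}\g+2\Ric(\hat\g),
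\end{equation}
where $\hat g=\eta+\hat h$.

The role of $H$ is to enforce
\begin{equation}\label{meangauge}
\bar w_{00}+\bar w_{33}=0,\qquad \bar w=\av w .
\end{equation}
We therefore couple \eqref{weq} to
\begin{equation}\label{Heq}
tH'\av{M_{00}+M_{33}}=\big\langle t^2(P+\dr_t^2)w-S\big\rangle_{00}+\big\langle t^2(P+\dr_t^2)w-S\big\rangle_{33}.
\end{equation}
Here $\av{M_{00}+M_{33}}$ is close to $-2$. After an integration by parts, the right side depends only on $(t,w,Ew,H)$. So \eqref{weq} and \eqref{Heq} form a quasilinear wave system coupled to an ordinary differential equation. The usual local existence, continuation and persistence of regularity results apply to it. By uniqueness it preserves invariance. It also implies $\dr_t^2(\bar w_{00}+\bar w_{33})=0$.

Three steps remain. We choose data in Section \ref{sec data}, solve the system in Section \ref{sec solve}, and prove $\Upsilon=0$ in Section \ref{sec gauge}.

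\section{Construction of initial data}\label{sec data}

In case (A) we take $w=\dr_tw=0$ and $H=0$ at a large time $T$, and later let $T\to\infty$. The constraint equations are not needed there. In case (B) we must solve them.

\begin{lemma}\label{constraints}
Fix $s\ge4$. For large $T$, there are smooth invariant vacuum data on $\{t=T\}$ which differ from the data induced by $\hat\g$ by $O(T^{-N})$ in $H^s$, for every $N$.
\end{lemma}

\begin{proof}
Let $(\gamma,K)$ be the data induced by $\hat\g/T$. By Proposition \ref{app}, in the frame $E_i$ we have $\gamma=\delta+o(1)$ and
\[
|E\gamma|+|K|+|EK|+|\Ric(\gamma)|\lesssim T^{-1},\quad |\av{\Ric(\gamma)}_z|\lesssim T^{-3/2},\quad \av{K_{11}+K_{22}}=\frac{2+o(1)}T .
\]
Let $D$ be the linearised constraint map. Its adjoint $D^*$ acts on a function $\mathsf n$ and a vector field $X$. Up to negligible multiples of the constraints, it controls
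\[
f_1=\LL_X\gamma+2\mathsf nK,\qquad f_2=\nabla^2\mathsf n-\mathsf n\big(\Ric(\gamma)+(\tr K)K-2K^2\big)+\LL_XK,
\]
see \cite{Mon}. We claim that invariant pairs satisfy
\begin{equation}\label{KID}
\|\mathsf n\|_0+\|X\|_0\lesssim T^C(\|f_1\|_0+\|f_2\|_0).
\end{equation}
In the inequalities below we omit terms bounded by the right side of \eqref{KID}.

The components of $X$ have mean zero by invariance, so $\|X\|_0\lesssim T^{1/2}\|EX\|_0$. Integration by parts gives Korn's inequality $\|EX\|_0\lesssim\|\LL_X\gamma\|_0+T^{-1}\|X\|_0$. Hence
\[
\|EX\|_0\lesssim T^{-1}\|\mathsf n\|_0,\qquad \|X\|_0\lesssim T^{-1/2}\|\mathsf n\|_0,\qquad \|\LL_XK\|_0\lesssim T^{-3/2}\|\mathsf n\|_0 .
\]
The equation for $f_2$ and interpolation give $\|EE\mathsf n\|_0\lesssim T^{-1}\|\mathsf n\|_0$. So $\|E\mathsf n\|_0\lesssim T^{-1/2}\|\mathsf n\|_0$ and $\|\mathsf n^F\|_0\lesssim T^{-1}\|\mathsf n\|_0$. The fibre average of $f_2$ then gives $T^{-1}\|\mathsf n^S\|_0\lesssim T^{-3/2}\|\mathsf n\|_0$. Finally, the mean of $(f_1)_{11}+(f_1)_{22}$ gives $T^{-1}|\av{\mathsf n}|\lesssim T^{-3/2}\|\mathsf n\|_0$. For large $T$ these bounds prove \eqref{KID}.

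The operator $DD^*$ is self-adjoint and elliptic in the sense of Douglis and Nirenberg. Its coefficients and ellipticity constants are polynomially bounded in $T$. By \eqref{KID} and elliptic estimates, $D^*(DD^*)^{-1}$ is a right inverse of $D$ on invariant fields, of norm $O(T^{C_s})$ from $H^{s-2}\times H^{s-1}$ to $H^s\times H^s$. The constraints of $(\gamma,K)$ are $O(T^{-N})$ for every $N$. The contraction principle gives the correction, and it is smooth by elliptic regularity.
\end{proof}

We turn these data into data for \eqref{weq} and \eqref{Heq}. Keep the shift of $\hat\g$, and multiply its lapse by a constant so that \eqref{meangauge} holds at $t=T$. The second fundamental form determines $\dr_tw_{ij}$. The condition $\Upsilon=0$ determines $\dr_tw_{0\mu}$ as an affine function of $H(T)$. In $\dr_t\bar w_{00}$ the coefficient of $H(T)$ has size $T^{-1}$, so we can choose $H(T)$ such that $\dr_t(\bar w_{00}+\bar w_{33})=0$. All these data are invariant and $O(T^{-N})$.

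In both cases, \eqref{meangauge} therefore holds as long as the solution exists, and $\bar w$ is diagonal.

\section{Solving the system}\label{sec solve}

Write
\[
w=\bar w+t^{-1}(u+f),\qquad W_\mu=tE_\mu w,\qquad p_\pm=W_0^F\mp W_3,
\]
where $u$ is slow and $f$ is fast. Fix $k\ge5$ and set
\[
\E=\|W\|_k+|\bar w|+|H|+\|u\|_k+t^{1/2}\|\dr_tu\|_{k-1}.
\]
Since $e_3f=W_3$, we have $\|f\|_k\lesssim\|W\|_k$.

\begin{prop}\label{energy}
There are $t_k$, $C_k$ and a functional $\tilde\E$, uniformly equivalent to $\E$, such that whenever $t\ge t_k$ and $\E\le t^{-2}$,
\[
|t\dr_t\tilde\E|\le C_k\tilde\E+C_{k,N}t^{-N}\qquad\text{for every }N .
\]
\end{prop}

It is essential that $C_k$ does not depend on $N$. In the proof we write $X\preceq\E$ for $X\le C_k\E+C_{k,N}t^{-N}$, and we assume $\E\le t^{-2}$.

\subsection{The source}

\begin{lemma}\label{source}
We have $\|S\|_k+|tH'|\preceq\E$. Moreover
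\begin{equation}\label{Sform}
S=\sum c\,Z+\sum c'u+t^{-1/2}S',\qquad \|S'\|_{k-1}\preceq\E .
\end{equation}
Here $Z$ runs over the components of $\bar w$, $H$, $\av{W_0}$, $p_\pm$ and $f$, the coefficients $c,c'$ lie in $\Sy$, and $\av{c'}_z\in t^{-1/2}\Sy$.
\end{lemma}

\begin{proof}
We examine \eqref{Sdef}. We have $tE\hat h,\ tEE\hat h\in\Sy$. So the terms of $S$ that are at least quadratic in $(w,H)$ are bounded in $H^k$ by $t\E^2\le t^{-1}\E$. The term $\Ric(\hat\g)$ is $O(t^{-N})$. It remains to consider the linear terms.

By Proposition \ref{app}(iv), the second, third and fourth terms of \eqref{Sdef}, and the commutator term, contribute expressions $cW$, $cw$ and $cH$ with $c\in\Sy$. The first term contributes a multiple, in $\Sy$, of
\[
t^2(\hat g^{-1}w\hat g^{-1})^{\rho\sigma}E_\rho E_\sigma\hat h .
\]
The part $t^{-1}(u+f)$ of $w$ gives $c'u+cf$ with $c,c'\in\Sy$. By Proposition \ref{app}(ii) and (iii), $\av{tEE\hat h}_z\in t^{-1/2}\Sy$. The other factors depend only on $t$ modulo $t^{-1}\Sy$, so $\av{c'}_z\in t^{-1/2}\Sy$.

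The part $\bar w$ could give a coefficient of size $t$, and this is where \eqref{meangauge} is used. We may replace $\hat g$ by $\eta+\bar h$, with an error $c\bar w$. Both $\bar h$ and $\bar w$ are diagonal with opposite $00$ and $33$ entries. So the operator acting on $\hat h$ is a combination of $E_0^2-E_3^2$, $E_1^2$ and $E_2^2$. Each of these maps $\hat h$ into $t^{-2}\Sy$, by Proposition \ref{app}(ii) and (iii). Hence this part is also of the form $c\bar w$.

This proves $\|S\|_k\preceq\E$. The bound for $tH'$ follows from \eqref{Heq}, after integrating by parts and using $|EG|\lesssim t^{-1}$. To obtain \eqref{Sform}, note that $W_a=t^{-1/2}e_a(u+f)$ and $W_0^S=\dr_tu-u/t$ are both $O(t^{-1/2}\E)$ in $H^{k-1}$, while $W_0^F$ and $W_3$ are combinations of $p_\pm$.
\end{proof}

\subsection{The top-order estimate}

Let
\[
\E_1^2=t^2\sum_{|I|\le k}\big\langle|\dr_te^Iw|^2+G^{ij}E_ie^Iw\cdot E_je^Iw\big\rangle+|\bar w|^2+H^2 .
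\]
Then $\E_1$ is equivalent to $\|W\|_k+|\bar w|+|H|$. We claim that
\begin{equation}\label{E1}
|t\dr_t\E_1|\preceq\E .
\end{equation}
The vector fields $E_i$ are divergence free, and $EG$ and the commutators of the frame are $O(t^{-1})$. By the basic energy identity and Lemma \ref{source}, it is enough to show that
\[
\|[e^I,P]w\|_0\lesssim t^{-2}\E\qquad\text{for }|I|\le k .
\]

The matrix $G$ is a smooth function of $g=\eta+\bar h+\bar w+t^{-1}(\hat h_1+u+f)$. Hence $\|e_iG\|_{k-1}\lesssim t^{-1}$. Also $\|E_jE_\mu w\|_{k-1}\lesssim t^{-1}\E$. This handles the terms in which a derivative falls on $G$.

The other terms come from $[e_a,E_b]$, which is a constant multiple of $t^{-1/2}E_3$. They are of the form $t^{-1/2}G^{b\mu}e^{I'}E_\mu E_3w$ with $|I'|\le k-1$, or better. If $\mu\in\{1,2\}$, then $t^{-1/2}E_\mu E_3w=t^{-2}e_\mu W_3$. If $\mu\in\{0,3\}$, then $G^{b\mu}=O(t^{-1})$, because $\bar h+\bar w$ is diagonal. This proves \eqref{E1}.

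\subsection{The potential}

The energy $\E_1$ controls only $t^{-1/2}\|u\|_{k+1}$. We recover the factor $t^{1/2}$ by giving up one derivative.

Let $d_a=(1+\bar h_{33})/(1+\bar h_{aa})$ and $\Delta_d=\sum_ad_ae_a^2$. We rewrite \eqref{weq} as
\begin{equation}\label{wflat}
t^2(-\dr_t^2+E_3^2)w+t\Delta_dw=\mathcal F,\qquad \mathcal F=tH'M+S+S^\sharp .
\end{equation}
The term $S^\sharp$ comes from the difference between $G$ and its value at $\eta+\bar h$. It is a sum of terms $c\,e_3W_\mu$ with $c\in\Sy$, plus terms that are $O(t^{-1/2}\E)$ in $H^{k-1}$. In particular $\|\mathcal F\|_{k-1}\preceq\E$.

\begin{lemma}\label{NF}
There are slow tensors $S_0,S_1,S_2$ such that
\begin{equation}\label{ueq}
t\dr_t^2u-\Delta_du=S_0+\dr_tS_1+t^{-1/2}S_2,
\end{equation}
with $\|S_0\|_k+\|S_1\|_k\lesssim\E_1$ and $\|t\dr_tS_0\|_{k-2}+\|S_2\|_{k-1}\preceq\E$.
\end{lemma}

\begin{proof}
The slow part of \eqref{wflat} is
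\[
t\dr_t^2u-\Delta_du=-\mathcal F^S+2\dr_tu-2u/t .
\]
The last two terms go into $S_2$. So does the slow part of $tH'M$, since $M$ depends only on $t$ up to $O(t^{-1})$. So do the terms $\av{c'}_zu$ of \eqref{Sform}. In the fibre averages of $c\,e_3W_\mu$ and of $cf=c\,e_3^{-1}W_3$, we move $e_3$ or $e_3^{-1}$ onto the fast part of $c$. We are left with terms $\av{cZ}_z$, where $c\in\Sy$ and $Z$ is a component of $\bar w$, $H$, $\av{W_0}$ or $p_\pm$.

Set $D=E_0\pm E_3$ if $Z$ is a component of $p_\pm$, and $D=E_0$ otherwise. We claim that
\begin{equation}\label{DZ}
\|tDZ\|_{k-2}+t^{-1/2}\|tDZ\|_{k-1}\preceq\E .
\end{equation}
For $\bar w$, $H$ and $\av{W_0}$, this follows from $t\dr_t\bar w=\av{W_0}$, from Lemma \ref{source}, and from the mean of \eqref{wflat}. For $p_\pm$, the fast part of \eqref{wflat} gives
\[
t(E_0\pm E_3)p_\pm=p_\pm+\Delta_df-\mathcal F^F .
\]
We have $\|\Delta_df\|_{k-2}\lesssim\E$. Since $t^{-1/2}e_af=W_a^F$, we also have $t^{-1/2}\|\Delta_df\|_{k-1}\lesssim\E$. This proves \eqref{DZ}.

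Let $D_0$ be $\dr_\vartheta\pm e_3$ or $\dr_\vartheta$, according to the choice of $D$. Its flow is periodic. So we can write $c=c_\flat+D_0c_\sharp$ with $c_\flat,c_\sharp\in\Sy$ and $D_0c_\flat=0$. On $\Sy$, the operator $D-D_0$ takes values in $t^{-1}\Sy$. Since $\av{D\,\cdot}_z=\dr_t\av{\cdot}_z$, we obtain
\[
\av{cZ}_z=\av{c_\flat Z}_z+\dr_t\av{c_\sharp Z}_z-\av{c_\sharp DZ}_z+t^{-1}\av{c''Z}_z,\qquad c''\in\Sy .
\]
We put the slow part of the first term into $S_0$, that of the second into $\dr_tS_1$, and the rest into $S_2$. The bounds follow from \eqref{DZ} and from
\[
t\dr_t\av{c_\flat Z}_z=\av{(tDc_\flat)Z+c_\flat\,tDZ}_z. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{energy}]
Set $\tilde u=u+\Delta_d^{-1}S_0$ and $\pi=t^{1/2}\dr_tu-t^{-1/2}S_1$. By Lemma \ref{NF},
\[
t\big\|\dr_t\tilde u-t^{-1/2}\pi\big\|_k\preceq\E,\qquad t\big\|\dr_t\pi-t^{-1/2}\Delta_d\tilde u\big\|_{k-1}\preceq\E .
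\]
Let $\E_2^2=\|\pi\|_{k-1}^2+\sum_ad_a\|e_a\tilde u\|_{k-1}^2$. The two terms with the factor $t^{-1/2}$ cancel in the derivative of $\E_2^2$, and $t\dr_td_a$ is bounded. So $|t\dr_t\E_2|\preceq\E$. Since $S_0$ and $S_1$ are bounded by $\E_1$, the sum $\tilde\E=\E_1+\E_2$ is equivalent to $\E$. We conclude with \eqref{E1}.
\end{proof}

\subsection{Existence}

In case (B), $\E(T)=O(T^{-N})$ for every $N$, and $t/T$ is bounded. Proposition \ref{energy} and a continuity argument give a solution on $[T,e^{\tau_1}T]$ with $\E=O(T^{-N})$.

In case (A) we solve backwards from zero data at time $T$. As long as $\E\le t^{-2}$, Proposition \ref{energy} gives, for $N>C_k$,
\[
\E(t)\lesssim\int_t^T\Big(\frac st\Big)^{C_k}s^{-N}\,\frac{ds}s\lesssim t^{-N},
\]
uniformly in $T$. Take $k=5$ and $N>\max(C_5,2)$. The bound improves the assumption $\E\le t^{-2}$ for $t\ge t_0$, where $t_0$ does not depend on $T$. So the solution exists on $[t_0,T]$.

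By compactness, a subsequence converges as $T\to\infty$ to an invariant solution on $[t_0,\infty)\times\N$, with $\E=O(t^{-N})$ for every $N$. For each larger $k$, the same estimate holds for $t$ large. By persistence of regularity, the limit is smooth on $[t_0,\infty)\times\N$.

In both cases, the equations show that $H$, $H'$ and $E^Iw$ for $|I|\le2$ are $O(t^{-N})$ for every $N$. With Proposition \ref{app}(ii), this gives \eqref{ansatz}.

\section{Propagation of the gauge condition and conclusion}\label{sec gauge}

\subsection{The gauge condition}

By \eqref{reduced} and the contracted Bianchi identities,
\begin{equation}\label{Ups}
\Box_\g\Upsilon+\Ric(\g)\cdot\Upsilon=0 .
\end{equation}
In case (B), $\Upsilon$ vanishes at $t=T$. The constraints and \eqref{reduced} then give $\dr_t\Upsilon=0$ there, so $\Upsilon=0$.

In case (A), $\Upsilon$, $E\Upsilon$ and $\Ric(\g)$ are $O(t^{-N})$ for every $N$. The connection coefficients $\Gamma$ of $\g$ in the reference frame are $O(t^{-1})$. The only term of order zero in \eqref{Ups} that is not obviously $O(t^{-2})\Upsilon$ has the coefficient $g^{\rho\sigma}E_\rho\Gamma^\mu_{\sigma\nu}$. By the definition of curvature, this coefficient equals $E_\nu(g^{\rho\sigma}\Gamma^\mu_{\rho\sigma})$ up to Ricci terms and $O(t^{-2})$. So it is $O(t^{-2})$ by Proposition \ref{app}(iv). Thus
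\[
g^{\rho\sigma}E_\rho E_\sigma\Upsilon=O(t^{-1})E\Upsilon+O(t^{-2})\Upsilon .
\]
The energy estimate for $X(t)=\|tE\Upsilon\|_0+\|\Upsilon\|_0$ gives $X(t)\lesssim(T/t)^CX(T)$ for $T\ge t$. Letting $T\to\infty$, we find $\Upsilon=0$.

In both cases $\g$ solves \eqref{EVE}.

\subsection{Geodesic completeness}

Consider case (A) and a future directed causal geodesic with affine parameter $s$. The slices are compact, so it reaches every value of $t$. Write its tangent vector as $\dot t\,v$, with $v=E_0+v^iE_i$. Then $\sum_i(v^i)^2\le1+o(1)$, and the geodesic equation gives $dv^i/dt=O(t^{-1})$.

Let $\mathsf p=-\g(\dot tv,\dr_t)=t\dot t\,(1+o(1))$. We have $d\mathsf p/ds=-\frac12\dot t^2(\LL_{\dr_t}\g)(v,v)$. By \eqref{ansatz},
\[
(\LL_{\dr_t}\g)(v,v)=g(v,v)+(v^1)^2+(v^2)^2+\dr_\vartheta(F^++F^-)(v,v)+o(1).
\]
Since $g(v,v)\ge-1+o(1)$, it follows that
\[
\frac{d}{dt}\log\mathsf p\le\frac{1+o(1)}{2t}-\frac1{2t}\,\dr_\vartheta(F^++F^-)(v,v).
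\]

The function $\dr_\vartheta(F^++F^-)(v,v)$ is a finite sum of terms $\Re\,Y$, one for each mode. Along the geodesic,
\[
\frac{dY}{dt}=-i\omega Y+O(t^{-1/2}),\qquad \omega=n(1\mp v^3),\quad n\neq0 .
\]
Since $F^\pm$ has only $ab$ components, $|Y|\lesssim(v^1)^2+(v^2)^2\lesssim|\omega|+o(1)$. Fix $\mu>0$ and set $\beta=t^{-1}\Re\big(Y/(\mu+i\omega)\big)$. Then $\beta$ is bounded, $|\mu\beta|\le(C\mu+o(1))/t$, and
\[
\frac{d\beta}{dt}=-\frac{\Re\,Y}t+\mu\beta+O(t^{-3/2}).
\]
Therefore
\[
\frac d{dt}\Big(\log\mathsf p-\frac12\sum\beta\Big)\le\frac{\frac12+C\mu+o(1)}t .
\]
For small $\mu$ this gives $\mathsf p\lesssim t$. So $\dot t$ is bounded and $s\to\infty$. This completes the proof of Theorem \ref{main}.

\subsection{Proofs of Theorem \ref{geon} and Corollary \ref{cor}}

The profiles of Theorem \ref{geon} are constructed in Appendix \ref{app geon}, where \eqref{conc} is proved. They satisfy $|\chi_n|\circ\iota_2=|\chi_n|$.

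By \eqref{ansatz}, the leading part of the curvature comes from the second derivatives of $F^\pm/t$ in the directions $E_0,E_3$. Each wave contributes as a plane wave, with
\[
\mathbf E_\pm=-\tfrac12t^{-2}\dr_\vartheta^2F^\pm,\qquad |\mathbf E_\pm|=\tfrac12t^{-2}n|\chi_n| .
\]
The magnetic parts are $J\mathbf E_+$ and $-J\mathbf E_-$, up to a common sign. So the cross terms cancel in $|\mathbf E|^2+|\mathbf B|^2$, which equals $2|\mathbf E_+|^2+2|\mathbf E_-|^2+o(t^{-4})$. This is \eqref{BR}.

For Corollary \ref{cor}, write $\g=t(\eta+h)$. The map $\delta_\lambda$ sends $E_\mu$ to $\lambda^{-1}E_\mu$, and $\g_\lambda=t(\eta+h\circ\delta_\lambda)$. By \eqref{ansatz}, $|h|\lesssim t^{-1/4}$ and $|E^Ih|\lesssim t^{-1}$ for $|I|=1,2$. The stated bounds follow.

Now let $\g$ be the spacetime of Theorem \ref{geon} with index $n$. For $t\ge1$,
\[
|E(h\circ\delta_\lambda)|\le C|\chi_n|\circ\delta_\lambda+C_n\lambda^{1/4},
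\]
where $C$ does not depend on $n$. Choose $\lambda_n\to0$ so fast that the last term and $h\circ\delta_{\lambda_n}$ tend uniformly to zero, and set $\g_{(n)}=\g_{\lambda_n}$. Since $\av{|\chi_n|^2}=3$, the derivatives of $\g_{(n)}$ are bounded in $L^2_{loc}$, and \eqref{CV} holds. Let $\Omega_n$ be the preimage under $\delta_{\lambda_n}$ of the tubes $\{d(\cdot,x_n)\le n^{-1/2}\}$. These occupy a fraction $O(1/n)$ of the volume. The last claim follows from \eqref{conc} with $R=\sqrt n$. \qed

\appendix

\section{Construction of the bound states}\label{app geon}

Let $\mathcal X_n$ be the real Hilbert space of $\chi\in H^1(\N)$ such that $e_3\chi=in\chi$, $\chi\circ\iota_1=\chi$ and $\chi\circ\iota_2=\bar\chi$. For such $\chi$, the function $|\chi|$ is defined on $\mathbb T^2$ and is invariant. We minimise
\[
I(\chi)=\av{|e_1\chi|^2+|e_2\chi|^2}-n^2\big\langle|\chi|^2(-\Delta)^{-1}|\chi|^2\big\rangle
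\]
over $\chi\in\mathcal X_n$ with $\av{|\chi|^2}=3$. Here $(-\Delta)^{-1}$ annihilates constants. All the constants below are independent of $n$.

\paragraph{A lower bound.} Let $\mu$ be the probability measure on $\mathbb T^2$ proportional to $|\chi|^2$, and let $K^2=1+\av{|e_1\chi|^2+|e_2\chi|^2}$. The Green function of $\mathbb T^2$ is logarithmic, so for some constant $c_1>0$
\[
\big\langle|\chi|^2(-\Delta)^{-1}|\chi|^2\big\rangle=c_1\iint\log\frac1{d(x,x')}\,d\mu\,d\mu+O(1).
\]
We have $|\nabla|\chi||^2\le|e_1\chi|^2+|e_2\chi|^2$. The Hardy--Littlewood--Sobolev and Gagliardo--Nirenberg inequalities then give
\[
\iint d^{-1}\,d\mu\,d\mu\lesssim\|\chi\|_{L^{8/3}}^4\lesssim K .
\]
Since $\log\frac1d\le\log K+\frac1{Kd}-\log^+(Kd)$, we obtain
\begin{equation}\label{lower}
n^{-2}I(\chi)\ge\frac{K^2}{n^2}-c_1\log K+c_1\iint\log^+(Kd)\,d\mu\,d\mu-C .
\end{equation}

\paragraph{Existence.} By \eqref{lower}, minimising sequences are bounded in $H^1$. By Rellich's theorem the second term of $I$ passes to the limit, so a minimiser $\chi_n$ exists. The gradient of $I$ has the symmetries that define $\mathcal X_n$. Hence, for some real $\Lambda$,
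\[
-\Delta\chi_n-2n^2\big((-\Delta)^{-1}|\chi_n|^2\big)\chi_n=\Lambda\chi_n .
\]
The function $\chi_n$ is smooth by elliptic regularity. Set
\[
\varphi=\tfrac12(-\Delta)^{-1}|\chi_n|^2+c_0,\qquad 4n^2c_0=\Lambda+2\sqrt2\,n .
\]
Then $\psi=\chi_n/n$ is a stationary solution of \eqref{SN}.

\paragraph{Concentration.} Let $\zeta$ be a real radial bump function supported in the unit disc. Near the fibre over the origin take $\chi=n\,\zeta(nx,ny)e^{inz}$, and normalise $\zeta$ so that $\av{|\chi|^2}=3$. This test function gives $n^{-2}I(\chi_n)\le C-c_1\log n$. Comparing with \eqref{lower}, we find for the minimiser
\[
\frac{K^2}{n^2}-c_1\log\frac Kn+c_1\iint\log^+(Kd)\,d\mu\,d\mu\le C .
\]
So $K$ is comparable to $n$, and $\iint\log^+(nd)\,d\mu\,d\mu\le C$. There is therefore a point $x_n$ with $\int\log^+(n\,d(x,x_n))\,d\mu(x)\le C$. Markov's inequality gives \eqref{conc}. \qed

\end{document}
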